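\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\sN}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Poissonian gaps for quadratic polynomials]{Poissonian gaps for random quadratic polynomials at almost all scales}
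\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha,\beta$ be independent and uniform in $[0,1]$. We show that the gaps between the points $\alpha n^2+\beta n \bmod 1$, $n\le N$, are asymptotically exponentially distributed, in probability, as $N\to\infty$ in a set of logarithmic density one. The same holds for almost every fixed $\alpha$ when only $\beta$ is random.

No correlations of order greater than two are computed. We deduce the result from a characterization of the planar Poisson process: it is the only point process with Poisson first and second moments that is invariant under translations, quadratic shears and one area-preserving diagonal map. With linear shears in place of quadratic ones, a random affine lattice is a counterexample.
\end{abstract}

\maketitle

\section{Introduction}

By Weyl's theorem, the values of a polynomial with an irrational leading coefficient are equidistributed modulo one. Far less is known about how the first $N$ values are arranged at the scale $1/N$ of their mean spacing.

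\begin{definition}
For $\alpha,\beta\in\R$, let $\delta_1,\ldots,\delta_N$ be the lengths of the arcs into which the points $\alpha n^2+\beta n$, $1\le n\le N$, cut the circle $\R/\Z$. Put
\[
\mathcal D_N(\alpha,\beta)=\sup_{\lambda\ge0}\Big|\frac1N\#\{i:N\delta_i>\lambda\}-e^{-\lambda}\Big|.
\]
The gaps are \emph{Poissonian} along a sequence of $N$ if $\mathcal D_N\to0$ along it.
\end{definition}

Independent uniform points have Poissonian gaps. The same is expected of a typical polynomial of degree at least two, as a model case of the conjecture of Berry and Tabor \cite{BT} on the spectra of integrable systems. See Rudnick and Sarnak \cite{RS} and Rudnick, Sarnak and Zaharescu \cite{RSZ} for monomials, and Zelditch \cite{Zel} and Marklof and Yesha \cite{MY} for related quadratic families with a linear term. Poisson statistics have been established for
\begin{itemize}
\item[(i)] almost all dilates of a lacunary sequence (Rudnick and Zaharescu \cite{RZ}),
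\item[(ii)] lattice points near a random curve that depends on infinitely many parameters (Sinai \cite{Sinai}, Major \cite{Major}),
\item[(iii)] squares modulo highly composite integers (Kurlberg and Rudnick \cite{KR}), and $\alpha n^2$ along a subsequence for certain very well approximable $\alpha$ \cite{RSZ}.
\end{itemize}

For polynomials of fixed degree with typical coefficients, the literature concerns correlations of bounded order. The pair correlation of $\alpha n^2$ is Poissonian for almost all $\alpha$ \cite{RS,HB}, and by a recent preprint \cite{Pair} for every irrational $\alpha$ of irrationality exponent less than three. Technau and Walker \cite{TW} treated its triple correlation at longer ranges. Lutsko, Rome and Technau \cite{LRT} obtained any given number of correlations of $\alpha n^d$ once $d$ is large enough, which approximates the gap distribution without determining it. Moments cannot settle the quadratic case directly. With probability $\gg N^{-6}$, all $N$ values of a random quadratic polynomial lie in a given arc of length $1/N$, so the seventh moment of the number of points in that arc is unbounded.

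We now state our results, first for polynomials and then for the point processes behind them.

\subsection{Quadratic polynomials}

\begin{theorem}\label{thm:poly}
We have
\begin{equation}\label{eq:main1}
\lim_{U\to\infty}\ \sup_{M\ge1}\ \frac1{\log U}\sum_{M<N\le UM}\frac1N\int_0^1\!\!\int_0^1\mathcal D_N(\alpha,\beta)\,d\alpha\,d\beta=0.
\end{equation}
Moreover, for almost every $\alpha$,
\begin{equation}\label{eq:main2}
\lim_{U\to\infty}\frac1{\log U}\sum_{N\le U}\frac1N\int_0^1\mathcal D_N(\alpha,\beta)\,d\beta=0.
\end{equation}
\end{theorem}

In particular, $\mathcal D_N\to0$ in measure along a set of $N$ of logarithmic density one. It also follows that for almost every pair $(\alpha,\beta)$ the gaps are Poissonian along a set of upper logarithmic density one.

\begin{remark}
Theorem \ref{thm:poly} falls short of the full conjecture. It leaves an exceptional set of lengths, it gives no rate, and it does not cover a prescribed linear coefficient such as $\beta=0$.
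\end{remark}

\subsection{Point processes invariant under shears}
Let $A\cong\R^3$ be the space of real polynomials of degree at most two. An element $P\in A$ acts on the plane by the shear $(t,s)\mapsto(t,s-P(t))$.

\begin{theorem}\label{thm:process}
Let $\Pi$ be a point process on $\R^2$ whose intensity is Lebesgue measure and whose second factorial moment measure is at most Lebesgue measure. Suppose that the law of $\Pi$ is invariant under all shears by $P\in A$, under horizontal translations, and under $(t,s)\mapsto(2t,s/2)$. Then $\Pi$ is a Poisson process.
\end{theorem}

\begin{remark}
A process invariant under linear shears is a stationary line process, and Davidson \cite{Dav} conjectured that such a process without parallel lines is a mixture of Poisson processes. Kallenberg \cite{Kal} disproved this by means of a random affine lattice. That example satisfies every hypothesis of Theorem \ref{thm:process} apart from invariance under shears of degree two. It governs the gaps of linear sequences \cite{Mar} and of $\sqrt n$ \cite{EM}.
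\end{remark}

\section{Overview of the proofs}

\subsection{The limiting process}
Consider the points $(n/N,\,N(\alpha n^2+\beta n+\gamma+k))$ with $n,k\in\Z$. Changing the coefficients shears this set, shifting $n$ translates it, and halving $N$ dilates it. After a logarithmic average over $N$, every limit therefore satisfies the hypotheses of Theorem \ref{thm:process}. The only arithmetic input is that the values of the polynomial are pairwise independent.

\subsection{Rigid fields}
Suppose that $\Pi$ is not Poisson. We maximize a measure of its distance from the Poisson process over a class of weighted processes attached to $\Pi$. Independence of pairs and triples shows that the maximizer is \emph{rigid}: the copies of it that can be joined closely to it form a compact set. These copies come from a locally compact group of symmetries, as for the systems of del Junco and Rudolph \cite{dJR}.

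Following Ratner's shearing method \cite{Rat}, we then examine how two configurations that nearly agree up to height $S$ drift apart. To first order the drift lies in a finite-dimensional space of polynomials, and a rigid field has only $S^{O(1)}$ distinguishable configurations up to height $S$. This is a bound on slow entropy in the sense of Katok and Thouvenot \cite{KT}. It lets us pass to weak limits and produce a rigid field that is exactly self-similar.

\subsection{Two parabolic strips}
Say that the part of this field in $[0,1]\times[-S,S]$ carries $b\log S$ units of information. We shrink $[0,1]$ repeatedly, keeping the height fixed. By self-similarity, each halving should lose $b\log2$ units on average. We show that it loses strictly more.

The reason is that a polynomial drift is controlled on a tall thin box by its sizes on two wide strips, one straight and one parabolic, that are tangent inside the box. A convexity inequality turns this into an inequality for entropies, once these are averaged over scales as in the work of Furstenberg \cite{Fur} and Hochman and Shmerkin \cite{HS}. The final comparison is similar in spirit to the entropy argument of Margulis and Tomanov \cite{MT}.

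\section{Auxiliary Results}

We write $B_M$ for the ball of radius $M$ in $A$ and $\dot y$ for the derivative of $y\in A$. Real numbers are regarded as constant polynomials. The parameter $S$ always runs through powers of two.

\subsection{Ergodic theory results}
A \emph{system} is a probability-preserving Borel action $(T_P)_{P\in A}$ on a standard space $(\Omega,\mu)$. A \emph{field} is a real Borel function $g(\omega;t,s)$ with
\[
g(T_P\omega;t,s)=g(\omega;t,s+P(t))
\]
which, for each $\omega$, vanishes off countably many vertical lines. These lines are its \emph{fibres}, and its restrictions to them are its \emph{profiles}. We put
\[
X(g)(\omega)=\sum_tg(\omega;t,0),\qquad \int g=\E X(g),\qquad\langle g,h\rangle=\int gh,
\]
and let $\|g\|$ and $\|g\|_1$ be the resulting $L^2$ and $L^1$ norms.

We call $g$ \emph{$L$-bounded} if $|g|\le L$, every profile has $L^1$ norm at most $L$, and $\|g1_{t\in I}\|_1\le L|I|$ for all intervals $I$. It is \emph{tame} if it is $L$-bounded for some $L$ and $\|g\|_1<\infty$. The Hilbert space $\cK(\Omega)$ is the closure of the tame fields, and we disintegrate its norm as $\|g\|^2=\int\|g\|_t^2\,dt$.

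The following is a version of Davidson's observation on second moments \cite{Dav}.

\begin{lemma}\label{lem:indep}
Let $k\in\{2,3\}$, and let $g_1,\ldots,g_k\ge0$ be tame fields on an ergodic system. Then
\[
\E\sum_{t_1,\ldots,t_k\ \mathrm{distinct}}\ \prod_ig_i(\omega;t_i,0)=\prod_i\int g_i.
\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume that the $g_i$ lie over disjoint compact intervals. By the ergodic theorem for the constants, the measures $\varrho_i=S^{-1}\sum_t\int g_i(\omega;t,s)\delta_{(t,s/S)}\,ds$ converge almost surely to measures invariant in the second coordinate. The limits are unchanged by $T_P$, which moves heights by a bounded amount, so they are deterministic.

Let $\vartheta\in C_c^\infty(A)$ be a probability density. As the $t_i$ are distinct, $(y(t_i))_i$ has a continuous density under $\vartheta$. The integral $\int\vartheta(y)\prod_iX(g_i)(T_{Sy}\omega)\,dy$ is the integral of this density against $\varrho_1\times\cdots\times\varrho_k$, so it tends to $\prod_i\int g_i$. By the ergodic theorem for $A$, it also tends to $\E\prod_iX(g_i)$.
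\end{proof}

In an ergodic system we therefore have $\operatorname{Cov}(X(g),X(h))=\langle g,h\rangle$. If $g,h$ are tame fields on two ergodic systems that have been joined, we write $\langle g,h\rangle_\omega$ for their inner product in the ergodic component of $\omega$. The covariance formula, applied to a vertical average of $gh$, gives
\begin{equation}\label{eq:overlap}
\E\Big|\frac1S\int_0^SX(gh)(T_s\omega)\,ds-\langle g,h\rangle_\omega\Big|^2\ll\frac1S.
\end{equation}

\begin{lemma}\label{lem:cont}
The law of $\langle g,h\rangle_\omega$ depends continuously on the joining.
\end{lemma}

\begin{proof}
In \eqref{eq:overlap}, replace $X(gh)$ by $\sum_IX(g1_I)X(h1_I)$, summed over a partition into intervals of length $\delta$. By Lemma \ref{lem:indep} the error is $O(\delta)$ in $L^1$, uniformly in the joining. The new expression is an inner product of two Hilbert-space-valued variables, one on each system, so its law is continuous.
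\end{proof}

We will use the following coordinates on an ergodic system. Choose countably many tame fields $g_i\ge0$, Lipschitz in $s$, with dense span in $\cK(\Omega)$. Record each fibre by its abscissa and the profiles of the $g_i$, not all zero. This gives a point $p$ of a locally compact space $\cY$, on which vertical translation is a continuous flow $p\mapsto p+s$. The fibres form a point process on $\cY$ with Radon intensity $\nu$, and $\cK(\Omega)=L^2(\cY,\nu)$.

\subsection{Compactness results}
Put $c_t=(\cdot-t)^2\in A$. A function of $y\in A$ is constant in the direction $c_t$ exactly when it depends only on $y(t)$ and $\dot y(t)$.

\begin{prop}[Velocity averaging \cite{GLPS}]\label{prop:average}
Let $m\in L^1(\R)$. The functions $y\mapsto\int F(t,y)\,dt$, where $|F(t,y)|\le m(t)$ and $F(t,\cdot)$ is constant in the direction $c_t$, form a precompact subset of $L^2_{\rm loc}(A)$. The same holds on any ball of $A$.
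\end{prop}

After truncating $m$, this is the $L^2$ averaging lemma for the equation $c_t\cdot\nabla F=0$. Its non-degeneracy condition holds because every non-zero linear form in $c_t$ is a non-zero polynomial in $t$.

\begin{prop}[Gleason--Yamabe; see \cite{MZ,HM}]\label{prop:GY}
Let $K$ be a compact subgroup of a second countable locally compact group $\cZ$. There is an open subgroup $\cZ'\supseteq K$ with arbitrarily small compact normal subgroups $\sN$ such that $\cZ'/\sN$ is a Lie group. The one-parameter subgroups of $\cZ$ form a Lie algebra $\mathfrak z$, the inverse limit of those of the groups $\cZ'/\sN$. For a closed subgroup $H$, compact neighbourhoods in $\cZ/H$ have topological dimension $\dim\mathfrak z/\mathfrak h$.
\end{prop}

\subsection{Entropy results}
For a measurable separable pseudometric $d$ on $(\Omega,\mu)$, put
\[
\sI[d](\omega)=-\log\mu\{\omega':d(\omega,\omega')\le1\}.
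\]

\begin{lemma}\label{lem:balls}
Suppose that every subset of $E\subseteq\Omega$ of $d$-diameter at most $2$ is a union of $C$ sets of $d'$-diameter at most $1$. Then $\int_E\exp(\sI[d']-\sI[d])\,d\mu\le C$. This remains true if the $d'$-balls are intersected with $E$.
\end{lemma}

\begin{proof}
The integral equals $\int d\mu(\omega')\int_{E\cap\{d(\cdot,\omega')\le1\}}e^{\sI[d']}\,d\mu$. Each of the $C$ pieces contributes at most $1$ to the inner integral.
\end{proof}

The next lemma is the midpoint convexity of submodular functions \cite{Mur}.

\begin{lemma}\label{lem:convex}
Fix a compactly supported probability measure on $\R^n$. For $x\in\Z^n$, let $H(x)$ be its entropy with respect to the grid of sides $2^{-x_i}$, and put $\bar H(x)=\frac1R\sum_{0\le j<R}H(x+j\mathbf 1)$. Then for $u\in\Z^n$,
\[
2\bar H(x)\le\bar H(x+u)+\bar H(x-u)+O_{n,u}(1/R).
\]
\end{lemma}

\begin{proof}
Submodularity of entropy gives $\bar H(p)+\bar H(q)\ge\bar H(p\vee q)+\bar H(p\wedge q)$. Since $H$ is Lipschitz, $\bar H(p+\mathbf 1)-\bar H(p)$ is constant up to $O(1/R)$ as $p$ ranges over a bounded set.

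Let $M=\max_iu_i$, and let $e$ be the indicator of the coordinates where this maximum is attained. Taking $p=x+u-(2M-1)\mathbf 1$ and $q=x-u$ gives $p\vee q=q+e$ and $p\wedge q=p-e$. Hence replacing $u$ by $u-e$ increases $\bar H(x+u)+\bar H(x-u)$ by at most $O(1/R)$. We repeat this until $u$ is a multiple of $\mathbf 1$, when the claim is clear.
\end{proof}

\section{General Framework}

For a tame field $f\ge0$ on an ergodic system, let $\Omega_f$ be the factor it generates. A \emph{copy} of $f$ is a field $f'$, on some ergodic system, with the same law as $f$. It determines a copy $g'$ of each $g\in\cK(\Omega_f)$. For two copies in the same ergodic system,
\begin{equation}\label{eq:copies}
\|g'-g''\|\to0\quad\text{uniformly as }\|f'-f''\|\to0.
\end{equation}
Indeed, $X(g)$ can be approximated by continuous functions of finitely many variables $X(1_If(\cdot+s))$.

\begin{definition}
The field $f$ is \emph{rigid} if there is $\eps>0$ such that, in every ergodic system, the copies of $f$ within distance $\eps$ of a given copy form a totally bounded set.
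\end{definition}

\subsection{Existence of a rigid field}

\begin{prop}\label{prop:exist}
Let $\Pi$ be an $A$-ergodic point process with Lebesgue intensity and no two points on a vertical line. Suppose that it is not Poisson on $[0,1]\times\R$. Then $\Pi$ can be joined to a rigid field over $[0,1]$ that has positive mass on the vertical lines through the points of $\Pi$.
\end{prop}

\begin{proof}
Choose $a\in C_c([0,1]\times\R)$ with $0\le a\le1$ and $\E\prod_{\Pi}(1-a)\ne e^{-\int a}$. Let $h$ be the field with profile $a(t,s_0-s)$ for each $(t,s_0)\in\Pi$, and say that it is $L$-bounded. Write $\tilde g$ for the vertical convolution of $g$ with a fixed smooth probability density of small support, and put
\[
\Phi(g)=\pm\Big(\E\prod_t\big(1-\tilde g(\omega;t,0)\big)-e^{-\int g}\Big),\qquad\mathcal J(g)=\Phi(g)-\eta\int(g+g^2).
\]
We choose the density, the sign and $\eta>0$ so that $\mathcal J(h)>0$.

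Call an ergodic $L$-bounded field $0\le g\le1$ over $[0,1]$ \emph{admissible} if it has a joining with $h$ in which
\begin{equation}\label{eq:admissible}
\langle\psi,g\rangle\le\langle\psi,h\rangle\quad\text{for all fields }\psi\ge0\text{ on }\Omega_g.
\end{equation}
If $g,g'$ are admissible fields on one ergodic system, then so is any $0\le g''\le(g+g')/2$. To see this, attach $h$ relatively independently over $\Omega_g$ or over $\Omega_{g'}$, and average the two joinings.

\emph{A maximizer exists.} Let $g_n$ be an admissible maximizing sequence, each term joined to $h$. Record every fibre by its abscissa and its two profiles, with the weak* topology on profiles. Lemma \ref{lem:indep} bounds the first two moments of these point processes, so we may pass to a limit in law. The upper bounds on pairs persist. Hence distinct points of the limit have distinct abscissae, and the limit is a field $g$ joined to $h$. As in \eqref{eq:overlap}, almost all ergodic components of $g$ have the same intensity.

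Inequality \eqref{eq:admissible} passes to the limit when $\psi$ is a continuous function of the fibre and the configuration, compactly supported in the fibre and smoothed in $s$. It then holds for all $\psi$, so almost every component is admissible.

Let $c=\lim\int g_n-\int g\ge0$. The fibres on which $\tilde g_n\le\delta$ contribute a term of variance $O(\delta)$ to $X(\tilde g_n)$, and therefore $\Phi(g_n)\to e^{-c}\Phi(g)$. This limit is positive and the penalty is lower semicontinuous, so some component maximizes $\mathcal J$. We call it $g$. Note that $\langle g,h\rangle\ge\|g\|^2>0$.

\emph{Its support.} By the covariance formula, the derivative of $\Phi$ at $g$ has the form $\psi\mapsto\langle\Gamma,\psi\rangle-\Phi(g)\int\psi$ with $\Gamma\in\cK(\Omega_g)$. Decreasing $g$ preserves admissibility and $\Phi(g)>0$, so $\Gamma\ge\eta$ wherever $g>0$. The set $W=\{\Gamma\ge\eta/2\}$ has finite measure.

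Let $g',g''$ be copies within $\eps$ of $g$ in an ergodic system, and let $V=g'-g''$. By \eqref{eq:copies} applied to $\Gamma$, the field $V$ is supported in $W$ apart from a set of measure $o(1)$ as $\eps\to0$. Thus
\[
\|V\|_1\ll\|V\|,\qquad\|V1_{W^c}\|_1=o(\|V\|).
\]

\emph{Rigidity.} Define the bilinear form
\[
\mathsf B(V_1,V_2)=\E\sum_{t_1\ne t_2}\tilde V_1(\omega;t_1,0)\tilde V_2(\omega;t_2,0)\prod_{t\ne t_1,t_2}\big(1-\tilde g(\omega;t,0)\big).
\]
We have $\int V=0$. So by Lemma \ref{lem:indep} with $k=3$, the second derivative of $\Phi$ along the segment from $g'$ to $g''$ is $\pm\mathsf B(V,V)+o(\|V\|^2)$. Both ends of the segment maximize $\mathcal J$ and its midpoint is admissible. For small $\eps$ it follows that
\[
\eta\|V\|^2\le|\mathsf B(V1_W,V1_W)|.
\]
Since $|\mathsf B(V_1,V_2)|\le\|V_1\|_1\|V_2\|_1$, the form $\mathsf B$ has a bounded kernel and is compact on $L^2(W)$. An infinite separated sequence of copies would give differences $V$ that tend to zero weakly but not in norm, contradicting the last display.
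\end{proof}

\subsection{The symmetry group}
From here to the end of \S\ref{sec:linear}, $f$ is rigid and $\Omega=\Omega_f$.

\begin{prop}\label{prop:group}
There are an ergodic extension $\hat\Omega$ of $\Omega$, a locally compact group $\cZ$ of automorphisms of $\hat\Omega$ commuting with $A$, and $\eps_0>0$, with the following properties.
\begin{itemize}
\item[(i)] The set $\{k\in\cZ:\|kf-f\|\le\eps_0\}$ is compact.
\item[(ii)] In any ergodic extension of $\hat\Omega$, every copy within $\eps_0$ of $f$ equals $kf$ for some $k\in\cZ$.
\item[(iii)] $\cK(\Omega)$ consists of the vectors of $\cK(\hat\Omega)$ fixed by the stabilizer $K$ of $f$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\eps_0$ be a third of the radius in the definition of rigidity. Countably many ergodic extensions of an ergodic system embed in a single one, namely a component of their relative product. So for each $\delta$, the number of $\delta$-separated copies within $\eps_0$ of a given copy is bounded over all extensions. We pass to an extension that attains these maxima for all rational $\delta$, after which no further extension adds a new copy to that ball. Repeating this for a dense set of copies (with radius $2\eps_0$), countably many times, gives an ergodic system in which it is true of every copy.

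Let $\mathcal O$ be the set of copies that can be reached from $f$ by steps of length at most $\eps_0$. Let $\hat\Omega$ be the factor generated by $\mathcal O$, and let $\cZ$ consist of the automorphisms commuting with $A$ and preserving $\mathcal O$. Given $f'\in\mathcal O$, take an ergodic self-joining of $\hat\Omega$ that identifies $f'$ on one side with $f$ on the other. The two sets $\mathcal O$ meet, so they coincide. The joining is therefore the graph of some $k\in\cZ$ with $kf=f'$, proving (ii). The same argument for the components of $\hat\Omega\times_\Omega\hat\Omega$ proves (iii). The copies reachable in a bounded number of steps form a precompact set, so (i) follows from the Arzel\`a--Ascoli theorem.
\end{proof}

We apply Proposition \ref{prop:GY}, and decrease $\eps_0$ so that the set in (i) lies in $\cZ'$. For $g\in\cK(\Omega)$, let $\dim g$ be the codimension in $\mathfrak z$ of the Lie algebra of its stabilizer. This is the topological dimension of the set of copies $g'$ with $f'$ close to $f$. By \eqref{eq:copies}, it does not depend on the rigid field $f$ chosen to generate $\Omega$.

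If $g_n\to g$ weakly and $\dim g_n\le d$, then $\dim g\le d$. Indeed, every $(d+1)$-dimensional subspace of $\mathfrak z$ contains a unit vector fixing $g_n$, and any limit of these vectors fixes $g$.

A \emph{smoothing} of $f$ is a field
\[
\phi=1_{|t|\le\ell}\ \chi\Big(\int\psi(k)\,kf\,dk\Big)\quad\text{with}\quad\|\phi-f\|<\eps_0/4.
\]
Here $\psi$ is a smooth, compactly supported, left $K$-invariant probability density on some $\cZ'/\sN$. The function $\chi$ is smooth, vanishes near $0$, and satisfies $0\le\chi(x)\le x$. Smoothings lie in $\cK(\Omega)$ and approximate $f$ arbitrarily well in both norms. The support of each profile of $\phi$ has bounded measure.

By Proposition \ref{prop:group}, the copies of $\phi$ close to $\phi$ are the fields $e^Y\phi$, where $Y$ is small in a finite-dimensional complement of the stabilizer. They form a smooth manifold, whose tangent space at $\phi$ we call $\sT$. We have $|e^Y\phi-\phi|\ll|Y|1_W$ pointwise, for a fixed set $W$ with $1_W$ tame. Consequently every copy of $\phi$, close or not, satisfies
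\begin{equation}\label{eq:dominate}
\|\phi'-\phi\|_t\le C\|\phi'-\phi\|\quad\text{for almost all }t.
\end{equation}
The elements of $\sT$ satisfy the same bound.

\subsection{Pairs of long orbits}
Call a sequence $(\omega_n,S_n)$, with $\omega_n\in\hat\Omega$ and $S_n\to\infty$, \emph{generic} if
\[
\int\vartheta(y)F(T_{S_ny}\omega_n)\,dy\to\int\vartheta\cdot\E F
\]
for all $\vartheta\in C_c(A)$ and all $F$ in a fixed countable subset of $L^1$. We take this subset large enough to give convergence in law, together with second moments, of $X(g)$ for the countably many fields under consideration. A set $E$ is \emph{regular} if every sequence in $E$ with $S_n\to\infty$ is generic. By the ergodic theorem and Egorov's theorem, there are regular sets of measure arbitrarily close to $1$. Their images in $\Omega$ are also called regular.

Given two generic sequences with the same $S_n$, we may pass to a subsequence along which the measures $dy\,\delta_{(T_{S_ny}\omega_n,\,T_{S_ny}\omega_n')}$ converge to $dy\,\lambda_y$. Almost every $\lambda_y$ is a self-joining of $\hat\Omega$. We call this a \emph{limit pair}, and use primes for fields on the second coordinate.

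\begin{lemma}\label{lem:pairs}
For every limit pair there are measures $\Lambda_{t,\sigma}$ on the triples $(p,p',u)$, with $p,p'\in\cY$ above $t$ and $u\in\R$, with the following property. For almost all $y$, in almost every ergodic component of $\lambda_y$,
\begin{equation}\label{eq:pairs}
\langle g,h'\rangle=\int\!\!\int g(p)\,h(p'+u\dot y(t))\,d\Lambda_{t,y(t)}\,dt\qquad(g,h\in\cK(\hat\Omega)).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat $g,h\in C_c(\cY)$ with $g,h\ge0$. Write $S=S_n$, and for $P\in B_{MS}$ put
\[
O(P)=\sum_{\substack{p\in\omega_n,\ p'\in\omega'_n\\|t-t'|\le\delta}}g(p+P(t))\,h(p'+P(t')),\qquad\bar O(P)=\frac1r\int_0^rO(P+s)\,ds.
\]
By Lemma \ref{lem:indep} and \eqref{eq:overlap}, the limit of $\bar O$ under $\lambda_y$ is within $O(\delta+r^{-1/2})$ in mean of $\langle g,h'\rangle_\omega$. We must show that it is nearly a function of $y$ of the stated form.

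First consider the pairs with $|t-t'|>C/S$. For such a pair and $0\le v\le v_0$, adding $v(\cdot-t)/(t'-t)$ to $P$ fixes $P(t)$ and adds $v$ to $P(t')$. If $C$ is large in terms of $v_0$, the result stays in $B_{(M+1)S}$. The mean contribution of these pairs is therefore bounded by a constant times the mean of $O$ with $h$ replaced by its average over $[0,v_0]$. In the limit this is $O(1/v_0+\delta)$, so we may discard them.

The remaining pairs are described by the measures
\[
\Lambda^n=\frac1S\sum_{p,p'}\int\delta_{(s/S,\ p+s,\ p'+s,\ S(t'-t))}\,ds.
\]
On a compact set, the number of partners $p'$ of a given $p+s$ is at most $X(h_1)(T_P\omega_n')$, for a fixed $h_1\in C_c(\cY)$ and any $P\in B_{MS}$ with $P(t)=s$. By the second moment bound, we may discard the terms with more than $C_1$ partners at a cost that tends to zero as $C_1\to\infty$. It follows that, along a subsequence, $\Lambda^n$ converges to a measure of the form $\Lambda_{t,\sigma}\,dt\,d\sigma$.

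Let $m(y)$ be the right-hand side of \eqref{eq:pairs}, with the same truncations. For $\vartheta\in C_c^\infty(A)$ we get $\int\vartheta(y)\bar O(Sy)\,dy\to\int\vartheta m$. Now expand $\int\vartheta(y)\bar O(Sy)^2\,dy$ as a sum over $p_1,p_2\in\omega_n$. When $|t_1-t_2|>\delta_1$, the values $y(t_1),y(t_2)$ are two out of three linear coordinates on $A$. These terms are thus the integral of a continuous function against $\Lambda^n\times\Lambda^n$, and they converge to the corresponding part of $\int\vartheta m^2$. The other terms contribute $O(C_1^2(\delta_1+1/r))$, by genericity and Lemma \ref{lem:indep}. Hence $\bar O(Sy)-m(y)$ is small in $L^2$ for large $r$, as required.
\end{proof}

In particular, $\langle g,h'\rangle_t$ and $\|g-g'\|_t$ are deterministic functions of $y$, constant in the direction $c_t$.

We compare configurations in two ways. Fix a continuous probability density $\varsigma$ of compact support, and for $g\ge0$ put
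\begin{gather*}
D_{g,S}(\omega,\omega')^2=\avg_{y\in B_1}\big|X(g)(T_{Sy}\omega)-X(g)(T_{Sy}\omega')\big|^2,\\
F_g(\omega)(t,s)=\sum_{t'}g(\omega;t',s)\,\varsigma(S(t-t')),\qquad e_{g,S,\ell}(\omega,\omega')=\int_{-\ell}^{\ell}\int_{-\ell S}^{\ell S}|F_g(\omega)-F_g(\omega')|\,ds\,dt.
\end{gather*}
Along a limit pair, $D_{g,S}^2$ tends to $\avg_{B_1}\|g-g'\|^2$.

\begin{lemma}\label{lem:two}
Along a limit pair, $e_{g,S,\ell}\to0$ for all $\ell$ if and only if $g=g'$ under almost every $\lambda_y$.
\end{lemma}

\begin{proof}
A non-zero integrable profile is not constant. So by \eqref{eq:pairs}, the second condition means that $\Lambda$ has full marginals on $\{g\ne0\}$ and satisfies $u=0$ and $g(p)=g(p')$ there. This holds for the pair $(\omega_n,\omega_n)$, so the bumps in $F_g$ coming from different fibres are asymptotically disjoint. Therefore $\iint\min(F_g(\omega_n),F_g(\omega'_n))$ tends to the integral of $\min(g(p)\varsigma(x),g(p')\varsigma(x-u))$ against $dx\,d\Lambda$. This equals $\lim\iint F_g(\omega_n)$ exactly under the same condition.
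\end{proof}

\begin{lemma}\label{lem:remez}
Let $\Delta(y)^2=\int_{-\ell}^\ell\delta(t,y)^2\,dt<\infty$, where $0\le\delta(t,y)\le C\Delta(y)$ and $\delta(t,\cdot)$ is constant in the direction $c_t$. Then
\[
\operatorname*{ess\,sup}_{B_M}\Delta\le M^{C'}\int_{B_1}\Delta\qquad(M\ge2),
\]
where $C'$ depends only on $C$ and $\ell$.
\end{lemma}

\begin{proof}
If $\mathcal T\subseteq[-\ell,\ell]$ omits measure at most $1/(2C^2)$, then $\Delta(y)^2\le2\int_{\mathcal T}\delta^2$. Hence $\Delta(y)\le2C\int_{\mathcal T}\delta(t,y)\,dt$, and here $\delta(t,y)\le C\Delta(y+rc_t)$ for almost all $r$.

The inner product of a unit vector with $c_t$ is a non-zero quadratic in $t$. So there is $\eta>0$ such that for $y\in B_{1+\eta}$, and all $t$ in such a set $\mathcal T$, the line $y+\R c_t$ meets $B_1$ in a segment of length at least $\eta$. We average over this segment, keeping $|r|\ge\eta/4$, and repeat the step with a second parameter $t'$ satisfying $|t'-t|\gg1$. The map $(t,r,r')\mapsto rc_t+r'c_{t'}$ has Jacobian $\asymp|r|(t-t')^2$ and bounded multiplicity. Therefore $\Delta\ll\int_{B_1}\Delta$ almost everywhere on $B_{1+\eta}$. Rescaling and iterating finishes the proof.
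\end{proof}

By \eqref{eq:dominate}, the lemma applies to $\Delta(y)=\|\phi-\phi'\|$ in any limit pair.

\subsection{Covering numbers and linearization}\label{sec:linear}
Let $d,d'$ be pseudometrics depending on $S$. We write $d'\prec_Cd$ if the hypothesis of Lemma \ref{lem:balls} holds for every regular set $E$ once $S$ is large in terms of $E$. We write $d'\prec d$ if this is so for some $C$.

\begin{prop}\label{prop:cover}
There is $\eta_0>0$ such that for every tame $g\ge0$ in $\cK(\Omega)$ and all $M,\ell,\eps>0$,
\[
D_{g,MS}/\eps\prec D_{f,S}/(10\eta_0),\qquad e_{g,S,\ell}/\eps\prec D_{f,S}/(10\eta_0).
\]
\end{prop}

\begin{proof}
Fix a smoothing $\phi$ and consider a limit pair with $D_{f,S}\le20\eta_0$. If $\eta_0$ is small, then \eqref{eq:copies} and Lemma \ref{lem:remez} give $\|\phi-\phi'\|\le\eps_0/2$ on $B_2$. So $\|f-f'\|\le\eps_0$ there, and $g'=k(y)g$ lies in a fixed compact subset of $\cK(\hat\Omega)$. By Lemma \ref{lem:pairs} and Proposition \ref{prop:average}, the functions $y\mapsto k(y)g$ obtained in this way form a precompact subset of $L^2(B_2;\cK(\hat\Omega))$.

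Now compare several configurations with a single reference configuration. Their mutual $D_{g,2S}$-distances tend to the distances between the corresponding functions, so only boundedly many can be $\eps/2$-separated. This is the first claim for $M=2$. Iterating with $g=f$ gives it for all $M$, and the second claim then follows from Lemma \ref{lem:two}.
\end{proof}

Say that $g$ has \emph{growth at most $b$} if, for all $\ell$ and $\eps$, there are sets of measure arbitrarily close to $1$ covered by $O(S^b)$ sets of $e_{g,S,\ell}$-diameter $\eps$. Iterating the case $g=f$, $M=2$ of Proposition \ref{prop:cover} shows that all tame $g\ge0$ in $\cK(\Omega)$ have growth at most some $b=b(f)$.

In the next two propositions we assume that the profiles of $f$ have bounded second derivatives, and we fix a smoothing $\phi$. Let $\mathsf D$ be the space of fields each of whose profiles is a multiple of the corresponding profile of $\partial_s\phi$.

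\begin{prop}\label{prop:linear}
There is a finite-dimensional translation-invariant space $\cV$ of polynomial maps $\kappa:A\to\sT$ with the following properties.
\begin{itemize}
\item[(i)] On the fibres above $t$,
\begin{equation}\label{eq:mode}
\kappa(y)=v(t,y(t))+\dot y(t)\,w(t,y(t)),
\end{equation}
where $v,w$ are polynomials in $(t,\sigma)$ of bounded degree with coefficients in $\sT$, and $w$ takes values in $\mathsf D$.
\item[(ii)] For a sequence of limit pairs with $\lim D_{\phi,S}\le\eps$ and $\eps\to0$, a subsequence of the functions $y\mapsto(\phi'-\phi)/\eps$ converges in $L^2_{\rm loc}$ to an element of $\cV$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\cV$ be the space of locally bounded measurable $\kappa:A\to\sT$ of the form \eqref{eq:mode}, with $v,w$ merely measurable and $w\in\mathsf D$. By Lemma \ref{lem:remez} and Proposition \ref{prop:average}, the $L^2(B_1)$ norm is a norm on $\cV$ with precompact unit ball. So $\cV$ is finite-dimensional. It is invariant under translations and dilations of $A$, and therefore consists of polynomials. Evaluating at $y=\sigma$ and $y=\sigma+(\cdot-t)$ gives (i).

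For (ii), Lemma \ref{lem:remez} shows that $\phi'=e^{Y(y)}\phi$ with $Y=O(\eps)$ on bounded sets. By Proposition \ref{prop:average}, a subsequence of $(\phi'-\phi)/\eps$ converges, in $L^2_{\rm loc}$ and almost everywhere, to some $\kappa:A\to\sT$.

Fix $t$ and $y(t)$. By \eqref{eq:pairs}, increasing $\dot y(t)$ by $x$ translates each profile of $\phi'$ by $ux$, where $u$ depends on the fibre. As $|\phi'-\phi|\ll\eps$, we have $u=O(\eps)$ on each fibre of $\phi$. The profile therefore changes by $ux\,\partial_s\phi+o(\eps)$. Elements of $\sT$ vanish on all other fibres, so $\kappa$ has the form \eqref{eq:mode}.
\end{proof}

We use (ii) as follows. Take finitely many pseudometrics, each an $L^2$ average over a bounded set of $y$ of differences of variables $X(\mathsf L\phi)(T_{Sy}\,\cdot)$. Here $\mathsf L$ is built from vertical convolution and multiplication by a bounded function of $t$. Each has a corresponding seminorm on $\cV$, the same average of $\|\mathsf L\kappa(y)\|$. Given $\theta>0$, let $\eps$ be small enough and then $S$ large enough. Then every subset of a regular set of $D_{\phi,S}$-diameter at most $\eps$ has a map to $\cV$ that preserves all these distances up to $\theta\eps$. We call such a map a \emph{chart}. In particular, there is $C$ such that for $\eps\le1/C$,
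\begin{equation}\label{eq:doubling}
2D_{\phi,S'}/\eps\prec_CD_{\phi,S}/\eps\qquad(S'=S/2,\ S,\ 2S).
\end{equation}

\begin{prop}\label{prop:schwarz}
Suppose that $\dim f<\infty$. Then $\eta_0$ can be chosen, independently of $\phi$, so that the following holds with some $C=C(\phi)$. For all tame $\psi\in\cK(\Omega)$ with $\|\psi-f\|\le\eta_0$, and all $\eps\le1/C$, we have $D_{\phi,S}/\eps\prec_CD_{\psi,S}/\eps$.
\end{prop}

\begin{proof}
Let $\mathfrak p$ be a complement in $\mathfrak z$ to the Lie algebra of $K$. Choose a norm on $\mathfrak p$, and then $\eta_0$, so that $\|e^Yf-f\|\ge4\eta_0$ for $1/2\le|Y|\le1$. Choose $\sN$ that fixes $\phi$ and moves $f$ by at most $\eta_0$.

Any copy $f'$ sufficiently close to $f$ is $kf$ with $k\in e^Y\sN$ and $Y\in\mathfrak p$ small. If $Y\ne0$, pick $j$ with $1/2\le j|Y|\le1$. Since $k^j\in e^{jY}\sN$,
\[
j\|k\psi-\psi\|\ge\|k^j\psi-\psi\|\ge4\eta_0-\eta_0-2\eta_0.
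\]
Thus $\|\phi'-\phi\|\ll|Y|\ll\|\psi'-\psi\|$ for such copies.

A set of $D_{\psi,S}$-diameter $2\eps$ has $D_{f,S}$-diameter at most $20\eta_0$. By Proposition \ref{prop:cover}, it splits into boundedly many pieces of very small $D_{f,S}$-diameter. For a limit pair taken within one piece, the last bound holds for all $y\in B_1$ outside a set of small measure. By Lemma \ref{lem:remez}, that set accounts for at most half of $\int_{B_1}\|\phi-\phi'\|^2$. So each piece has $D_{\phi,S}$-diameter $O(\eps)$, and we conclude by \eqref{eq:doubling}.
\end{proof}

\subsection{Weak limits}

\begin{prop}\label{prop:weak}
Let $g_n\ge0$ be tame fields on an ergodic system, each over a bounded interval and of growth at most $b$. If $g_n$ converges weakly to a tame field $f$, then $f$ is rigid.
\end{prop}

\begin{proof}
Suppose not. By Ramsey's theorem, there are sequences of copies of $f$ whose mutual distances tend to an arbitrarily small $r>0$. Choose indices independently from $[n,2n]$ and let $n\to\infty$. By Lemma \ref{lem:cont} we obtain an exchangeable self-joining $(f_1,f_2,\ldots)$ in which $\|f_i-f_j\|_\omega=r$ almost surely for $i\ne j$. By de Finetti's theorem, the $f_j$ are conditionally independent and identically distributed given their tail $\sigma$-algebra.

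Take $m>2b$ such sequences $(f_j^i)_j$, with tails $\mathcal T_i$ and distances satisfying $r_{i+1}\le r_i/4$. Join them one after another, relatively independently, by identifying $f_1^{i-1}$ with $f_3^i$. Finally, attach the original system along $f=f_1^m$. Let $\cF_i$ be generated by the first $i$ sequences and $\mathcal T_{i+1}$, with $\mathcal T_{m+1}$ trivial, and put $V_i=f_1^i-f_2^i$. Almost surely,
\[
\langle f,V_i\rangle_\omega\ge r_i^2/2-r_i\sum_{j>i}r_j>0.
\]
By weak convergence, we can fix $g=g_n$ and $\eta>0$ such that for each $i$ we have $\langle g,V_i\rangle_\omega\ge\eta$ with probability at least $3/4$.

In contrast, suppose that $V_i$ is resampled conditionally on $\cF_{i-1}$. Then its inner product with $g$ vanishes almost surely. Indeed, infinitely many such samples are mutually orthogonal, so their inner products with $g$ tend to zero, and these inner products are identically distributed.

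Let $\bar F_{V_i}$ be $F_{V_i}$ truncated at $\pm\sup|V_i|\sup\varsigma$, and consider
\[
\Theta=\int_\R\int_0^SF_g\,\bar F_{V_i}\,ds\,dt.
\]
In either joining, distinct fibres contribute $O(1/S)$ to $\Theta$ in $L^1$, by Lemma \ref{lem:indep}. So by \eqref{eq:overlap}, $\Theta$ is within any fixed distance of $\langle g,V_i\rangle_\omega\int\varsigma^2$ with probability $1-O(1/S)$.

Cover most of the space by $O(S^b)$ sets of small $e_{g,S,\ell}$-diameter. Let $Z$ be the index of the set containing $\omega$, with one extra value for the remainder. Outside the remainder, $Z$ and $V_i$ determine $\Theta$ up to a small error. We thus have an event, depending only on $(Z,V_i)$, that has probability at least $1/2$, but probability $O(1/S)$ after resampling. The conditional mutual information therefore satisfies
\[
I(Z;\cF_i\mid\cF_{i-1})\ge\tfrac12\log S-O(1).
\]
Summing over $i$ gives $\frac m2\log S\le H(Z)+O(1)\le b\log S+O(1)$, a contradiction.
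\end{proof}

\section{Proof of Theorem \ref{thm:poly}: Quadratic polynomials}

We assume Theorem \ref{thm:process}, which is proved in the next section. Let
\[
\Pi_N=\big\{\big(n/N,\ N(\alpha n^2+\beta n+\gamma+k)\big):n,k\in\Z\big\},
\]
with $\beta,\gamma$ uniform in $[0,1]$. For any $\alpha$, the values of the polynomial at distinct integers are pairwise independent and uniform modulo one. Points with the same $n$ are at least $N$ apart. Hence these processes are tight, and every limit of mixtures of them, as $N\to\infty$, satisfies the moment hypotheses of Theorem \ref{thm:process}.

The law of $\Pi_N$ is invariant under linear shears and under horizontal translation by $1/N$. Also, $\Pi_N$ is the image of $\Pi_{2N}$ under $(t,s)\mapsto(2t,s/2)$, and $\Pi_{N+1}$ is its image under a map close to the identity. If $N$ is chosen from $(M,UM]$ with weight $1/N$ and $U\to\infty$, every limit is therefore invariant under linear shears, translations and the dilation.

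Shearing by $ct^2$ changes $\alpha$ by $cN^{-3}$. If $\alpha$ is uniform, this preserves the law. For fixed $\alpha$, take a smooth $a\ge0$ of compact support and put
\[
F_N(\alpha)=\E\exp\Big(-\sum_{\Pi_N}a\Big),\qquad G_N(\alpha)=F_N(\alpha+cN^{-3})-F_N(\alpha).
\]
Since $F_N$ is periodic with Lipschitz constant $O(N^3)$, for $N\le N'$ we have
\[
\int_0^1G_NG_{N'}=\int_0^1F_{N'}(\alpha)\big(G_N(\alpha-cN'^{-3})-G_N(\alpha)\big)\,d\alpha\ll(N/N')^3.
\]
So $\frac1{\log U}\sum_{N\le U}G_N/N$ has mean square $O(1/\log U)$. It tends to zero almost everywhere along $U=e^{j^2}$, and hence along all $U$. Using countably many $a$ and $c$, we see that for almost every $\alpha$ the limits with $M=1$ are invariant under quadratic shears too. In both cases, Theorem \ref{thm:process} shows that the averaged law converges to the Poisson law.

Now let $\mu_{\alpha,\beta,N}$ be the law of $\Pi_N$ when only $\gamma$ is random. It is invariant under vertical translations. The Poisson law is ergodic for these, so it is an extreme point among such laws. It follows that $\mu_{\alpha,\beta,N}$ converges to it in probability with respect to the remaining parameters.

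The $\mu_{\alpha,\beta,N}$-probability that $(0,1]\times[0,\lambda]$ is empty equals $\frac1N\sum_i(N\delta_i-\lambda)^+$, so this tends to $e^{-\lambda}$ in probability. It is a convex function of $\lambda$ with right derivative $-\frac1N\#\{i:N\delta_i>\lambda\}$. The derivatives therefore converge, uniformly in $\lambda$ by monotonicity. This proves \eqref{eq:main1} and \eqref{eq:main2}. \qed

\section{Proof of Theorem \ref{thm:process}: Invariant point processes}

Suppose that $\Pi$ is not Poisson. By the second moment bound, almost every $A$-ergodic component has Lebesgue intensity and no two points on a vertical line. By the remaining symmetries, a positive proportion of the components are not Poisson on $[0,1]\times\R$.

Let $G$ be the group generated by the horizontal translations and the dilation $a(t,s)=(2t,s/2)$. It normalizes $A$, so it permutes the ergodic components, which we index by $z$.

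\begin{remark}\label{rem:meas}
We will choose auxiliary fields depending on $z$. The laws of $L$-bounded fields form a standard Borel space. The properties we ask of our choices are countable families of bounds on norms, covering numbers and measures of balls, so they are Borel. For a bound on the dimension of a smoothing, we use the box dimension of its set of nearby copies. By Lemma \ref{lem:cont}, such a bound says that certain compact sets of self-joinings are empty, which is also Borel. The Jankov--von Neumann theorem \cite{Kec} therefore lets us make these choices, and the constants in the bounds, measurable in $z$.
\end{remark}

\subsection{A self-similar rigid field}
Define the zoom of a field by
\[
(\sZ g)(a\omega;t,s)=\int_{-1}^1g(\omega;t/2,2s+r)\,dr.
\]
It preserves $L$-boundedness and bounds on growth, and it is injective on integrable profiles. Put $\varpi(t)=\min(1,e^{2-|t|})$.

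\begin{prop}\label{prop:self}
There is a random field $\xi\ge0$ whose law is invariant under $A$, horizontal translations and $\sZ$, with the following properties. In almost every component, $\xi$ is $L$-bounded, has growth at most $b$, and has constant positive mass per unit length. Moreover, $f=\varpi\xi$ is rigid and $\dim f<\infty$. The constants $L$ and $b$ do not depend on the component.
\end{prop}

\begin{proof}
We use the following construction twice. Let $g\ge0$ be a field on a $G$-invariant system, equivariant under horizontal translations and $L$-bounded in each component. Consider the law of the pair $(z,\varpi\sZ^ng)$, whose second entry lies in a weakly compact ball of $\cK(\Omega_z)$. Take a limit point of the Ces\`aro averages of these laws.

The result is a field $\xi$ with the required invariance. In almost every component, $\varpi\xi$ is a weak limit point of $\varpi\sZ^ng$. Along randomly chosen nested dyadic intervals, the mass of $\xi$ per unit length is a bounded martingale with a fixed law. So it is constant in each component, and it is $G$-invariant.

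\emph{First application.} Fix large $L$ and $b$. For each $n\in\Z$, cut the $t$-axis into intervals $I$ of length $2^n$, with an independent uniform shift. Rescale each $I$ to $[0,1]$ and attach the field of Proposition \ref{prop:exist}, all these fields being conditionally independent given $\Pi$. If there is no such field that is $L$-bounded and of growth at most $b$, attach zero. This gives a $G$-invariant system. Let $g$ be the sum of the fields attached to the unit intervals.

Up to an error that tends to zero in norm almost surely, $\varpi\sZ^ng$ comes from the single interval of length $2^n$ containing the origin. So $f=\varpi\xi$ is rigid by Proposition \ref{prop:weak}. The mean mass of $\sZ^ng$ within vertical distance $2$ of the points of $\Pi$ stays bounded below, so $\xi\ne0$ with positive probability. We condition on this invariant event and keep only the system generated by $\xi$.

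\emph{Second application.} Fix large $d$ and $b$. In each component choose a smoothing very close to $f$, and replace it by zero if its dimension exceeds $d$ or its growth exceeds $b$. Using randomly shifted intervals as before, assemble the restrictions of these smoothings to $[0,1]$ into a field $g$. The construction gives a new field $\xi_1$ on the same components.

As before, $f_1=\varpi\xi_1$ is rigid. By weak lower semicontinuity, $\dim f_1\le d$ in $\Omega_f$. Since $\sZ$ is a contraction for the mean $L^1$ norm per unit length, we can arrange that $\|f_1-f\|<\min(\eps_0/3,\|f\|)$ with positive probability. In such a component, any copy of $f_1$ close to $f_1$ extends to a copy of $f$ within $\eps_0$ of $f$. By Proposition \ref{prop:group}, it is $kf_1$ with $k$ in a compact set. So $f_1$ has finite dimension in its own system as well. We replace $\xi$ by $\xi_1$ and condition on a $G$-invariant event on which this holds, the mass is positive and the growth is bounded.
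\end{proof}

From now on $\Omega_z$ is a component of the system generated by $\xi$. As $\xi$ has the law of $\sZ^3\xi$, its profiles have bounded second derivatives.

For a dyadic interval $I\subseteq[0,1]$ of length $\rho=2^{-m}$, let $\sZ_I$ be the composition of a translation and $\sZ^m$ that takes $I$ to $[0,1]$. It identifies $\Omega_z$ with another component $\Omega_{z_I}$. Under this identification the ball $B_1$ of shears becomes an ellipsoid $\mathcal B$, whose elements have size $O(\rho^{-1})$ and slope $O(\rho^{-2})$ on $I$.

\subsection{Two parabolic strips}
Fix $z$, a smoothing $\phi$, and $t_0\in I$, and assume $m\ge2$. Put
\[
\tau=t-t_0,\qquad Q=\rho^{-3}\tau^2,\qquad\phi^I=\varpi\,\sZ_I\phi.
\]
Then $Q$ lies in a bounded multiple of $\mathcal B$. Let $I'\ni t_0$ be the dyadic interval of length $\rho^3$. We consider four pseudometrics at scale $S$, which correspond to the following seminorms on $\cV$:
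\begin{align*}
d_-(\kappa)^2&=\avg_{y\in B_1}\|\kappa(y)\|^2,&
d_0(\kappa)^2&=\avg_{y\in\mathcal B}\Big(\|\varpi\,\sZ_I\kappa(y)\|^2+\rho^{2C_1}\|\kappa(y)\|^2\Big),\\
d_+(\kappa)^2&=\avg_{y\in Q+B_1}\|\kappa(y)\|^2,&
d_1(\kappa)^2&=\avg_{y\in B_1}\rho^{-3}\|1_{I'}\kappa(y)\|^2.
\end{align*}
Thus $d_-$ is $D_{\phi,S}$, and $d_0$ dominates $D_{\phi^I,S}$ on $\Omega_{z_I}$. The constant $C_1$ is large in terms of the degree of $\cV$, and the term containing it only serves to make $d_0$ a norm.

\begin{lemma}\label{lem:strips}
On $\cV$ we have $d_0+d_1\ll\sqrt{d_-d_+}$, uniformly in $I$ and $t_0$.
\end{lemma}

\begin{proof}
Write $\mathsf a=d_-(\kappa)$ and $\mathsf b=d_+(\kappa)$. Translation by $Q$ changes $d_0$ and $d_1$ by bounded factors, since $\kappa$ has bounded degree and $Q,\dot Q$ are bounded on $I'$. After possibly translating and changing the sign of $Q$, we may assume $\mathsf a\le\mathsf b$. By \eqref{eq:dominate} we have $d_1\ll\mathsf a$, and the second term of $d_0$ is also $O(\mathsf a)$.

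For the first term, write $\kappa$ as in \eqref{eq:mode}, and let $v^\perp$ be the part of $v$ orthogonal to $\mathsf D$. The profiles involved have supports of bounded measure, so $\sZ_I$ is bounded on them. On $\mathsf D$ it gains a factor $\rho$, by integration by parts and Poincar\'e's inequality. Let $[p]=\sup_{|\sigma|\le1/\rho}\|p(t,\sigma)\|_t$. It then suffices to prove
\begin{equation}\label{eq:goal}
[v^\perp]+\rho[v]+\rho^{-1}[w]\ll\sqrt{\mathsf a\mathsf b}.
\end{equation}
In bounds for $[\,\cdot\,]$ we allow a fixed power of $1+|\tau|/\rho$, which the weight $\varpi$ absorbs.

Introduce
\[
W=\tau v+2\sigma w=\tau(v+\dot Qw)+2(\sigma-Q)w,
\]
and let $p$ be one of $v^\perp,w,W$. All $\sigma$-derivatives of $p$ are $O(\mathsf a)$ at $\sigma=0$ and $O(\mathsf b)$ at $\sigma=Q(t)$, uniformly in $t$. Let $p[i,j]$ be the divided difference of $p$ with $i$ nodes at $0$ and $j$ nodes at $Q(t)$. Where $|\tau|\gg1$ we have $|Q|\asymp\rho^{-3}$, and so
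\begin{equation}\label{eq:divided}
\|p[i,j]\|_t\ll\mathsf a\rho^{3j}+\mathsf b\rho^{3i}1_{j\ge1}.
\end{equation}
Now $p[i,j]$ is a polynomial in $t$ of bounded degree with coefficients in a fixed finite-dimensional space of fields. On such polynomials, the supremum over $t$ is comparable to the supremum outside any sufficiently short interval. Hence \eqref{eq:divided} holds for almost all $t$.

Apply Newton's interpolation formula, taking first $n$ nodes at $0$ and then alternating between $Q$ and $0$. Each factor $\sigma$ or $\sigma-Q$ is $O(1/\rho)$, so the term $(i,j)$ contributes $\rho^{1-i-j}\|p[i,j]\|_t$. Therefore
\begin{equation}\label{eq:newton}
[p]\ll\mathsf a\rho^{1-n}+\mathsf b\rho^{2n}\qquad(n\ge1).
\end{equation}
For $i\ge1$ we have $\tau\,v[i,j]=W[i,j]-2w[i-1,j]$, with $w[0,0]=0$. So the same argument bounds $v[i,j]$ by $\mathsf a\rho^{3j}+\mathsf b\rho^{3i-3}1_{j\ge1}$, and gives
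\begin{equation}\label{eq:newton2}
\rho[v]\ll\mathsf a\rho^{2-n}+\mathsf b\rho^{2n-2}.
\end{equation}

Choose $k\ge0$ with $\rho^{-k}\le\sqrt{\mathsf b/\mathsf a}<\rho^{-k-1}$. Take $n=k+1$ in \eqref{eq:newton} and $n=k+2$ in \eqref{eq:newton2}. Then $[v^\perp]$, $[W]$ and $\rho[v]$ are all $O(\sqrt{\mathsf a\mathsf b})$. Finally, $2\sigma w=W-\tau v$ gives $\rho^{-1}[w]\ll[W]+\rho[v]$, which proves \eqref{eq:goal}.
\end{proof}

\subsection{Zooming in loses information}
Let $t_0$ be uniform in $[0,1]$ and independent of $\omega$, and let $I_n\ni t_0$ be the dyadic interval of length $2^{-n}$. Put $\omega_n=\sZ_{I_n}\omega$, and let $x_n$ consist of the component $z_{I_n}$ and the rescaled point $t_0$. The sequence $(x_n,\omega_n)$ is stationary.

Fix $\delta=1/(100(b+1))$. We first choose $\eta_0$ that is valid in Propositions \ref{prop:cover} and \ref{prop:schwarz} for most $z$, and then choose smoothings $\phi=\phi_z$ very close to $f$. By the Hardy--Littlewood maximal inequality, there is a set $\cG$ of pairs $x=(z,t_0)$, of measure at least $1-\delta$, on which
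\begin{equation}\label{eq:good}
\|\phi-f\|\le\eta_0,\qquad\|\phi^{I_m}-\varpi\,\sZ_{I_m}\xi\|\le\eta_0,\qquad\|\phi1_{I_m}\|^2\gg|I_m|\qquad(m\ge m_0).
\end{equation}
By Remark \ref{rem:meas}, we may also assume that the constants in the bounds below are uniform on $\cG$.

For random variables $Y=Y_S$ on one component, we write $Y=O_*(B)$ if they are tight and all their limit laws as $S\to\infty$ have $L^2$ norm $O(B)$. We write $\E_*Y$ for the mean of any such limit law. By Lemma \ref{lem:balls},
\begin{equation}\label{eq:star}
d'\prec_Cd\quad\Longrightarrow\quad(\sI[d']-\sI[d])^+=O_*(1+\log C).
\end{equation}
For large parameters $R$ and $J$, we average over precisions:
\[
\bar\sI[d]=\frac1R\sum_{J\le j<J+R}\sI[2^jd],\qquad\sI(\omega,S)=\bar\sI[D_{\phi,S}](\omega).
\]

\begin{prop}\label{prop:loss}
Let $m\ge m_0$ and $x_0,x_m\in\cG$. Then
\[
\sI(\omega_0,S)-\sI(\omega_m,S)\ge Y\quad\text{for some}\quad Y=O_*(m),
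\]
uniformly in $R$ and $J\ge J_0$. If $R$ is large in terms of $x_0$ and $m$, and $J$ is large in terms of $x_0$, $m$ and $R$, then we may also take $\E_*Y\ge m\log2-O(1)$.
\end{prop}

\begin{proof}
Proposition \ref{prop:schwarz} at $z_{I_m}$, with $\psi=\phi^{I_m}$, gives $\sI(\omega_m,S)\le\bar\sI[d_0]+O_*(1)$. By Lemma \ref{lem:remez}, $d_0\ll\rho^{-C}d_-$ in every limit pair. So \eqref{eq:doubling} and \eqref{eq:star} give $\bar\sI[d_0]\le\bar\sI[d_-]+O_*(m)$, which is the first claim.

For the second claim, take $J$ so large that all the balls below lie in charts with negligible error. Each of our pseudometrics is then doubling, with a constant depending only on $\dim\cV$. Also $\bar\sI[d_-]-\bar\sI[d_0]=O_*(m)$, and we must bound its mean from below. Put $d_2=d_0+d_1$. We make three comparisons.

First, $T_{SQ}$ preserves the measure, carries $d_+$ to $d_-$, and changes $d_0$ by a bounded factor. Hence
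\begin{equation}\label{eq:c1}
\E_*\big(\bar\sI[d_+]-\bar\sI[d_0]\big)=\E_*\big(\bar\sI[d_-]-\bar\sI[d_0]\big)+O(1).
\end{equation}

Second, a vertical translation by a small $c$ moves a regular point by $O(\rho|c|)$ in $d_0$. By \eqref{eq:good} and Poincar\'e's inequality, it moves it by $\gg|c|$ in $d_1$. So the regular part of a $d_2$-ball of radius $2^{-j}$ has $\gg1/\rho$ disjoint translates inside the concentric $d_0$-ball of radius $O(2^{-j})$. They have equal measures, and therefore
\begin{equation}\label{eq:c2}
\bar\sI[d_2]\ge\bar\sI[d_0]+m\log2-O_*(1).
\end{equation}

Third, choose a basis $(e_i)$ of $\cV$ that is orthogonal for both $d_-$ and $d_+$. By Lemma \ref{lem:strips},
\[
d_2\Big(\sum_i\lambda_ie_i\Big)\ll\max_i|\lambda_i|\sqrt{d_-(e_i)d_+(e_i)}.
\]
Partition a regular set into the Voronoi cells of a maximal $2^{-J}\rho^{-C}$-separated set for $d_-$, and take a chart on each cell. Round the numbers $d_\pm(e_i)$ to powers of $4$. We refine the cells by the grids adapted to $2^jd_-$, to $2^jd_+$, and to their geometric mean. By Lemma \ref{lem:balls}, the information functions of the first two partitions are $\sI[2^jd_\mp]+O_*(1)$, and that of the third is at least $\sI[2^jd_2]-O_*(1)$. Applying Lemma \ref{lem:convex} in each cell gives, for large $R$,
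\begin{equation}\label{eq:c3}
\E_*\big(\bar\sI[d_-]+\bar\sI[d_+]-2\bar\sI[d_2]\big)\ge-O(1).
\end{equation}
Combining \eqref{eq:c1}, \eqref{eq:c2} and \eqref{eq:c3}, we obtain $\E_*(\bar\sI[d_-]-\bar\sI[d_0])\ge m\log2-O(1)$.
\end{proof}

Increase $m_0$ so that the last bound in the proposition is at least $m/2$. Let $H$ be a multiple of $m_0$, and let $\cG_H$ be the event that $x_0,x_H\in\cG$. On this event we add up Proposition \ref{prop:loss} over the consecutive visits of $x_0,x_{m_0},x_{2m_0},\ldots,x_H$ to $\cG$.

The return time to $\cG$ is integrable. So we can fix $R$ and then $J$, independently of $H$, such that the transitions for which they are not large enough have expected total length at most a very small multiple of $H$. For those transitions we use the first claim of the proposition. On $\cG_H$ we obtain
\begin{equation}\label{eq:block}
\sI(\omega_0,2^HS)-\sI(\omega_H,S)\ge Y'+Y'',\qquad Y'=\sI(\omega_0,2^HS)-\sI(\omega_0,S).
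\end{equation}
Here $Y''=O_*(H)$, and $Y'=O_*(H)$ by \eqref{eq:doubling}. After integrating over $x_0$,
\begin{equation}\label{eq:gain}
\E_*\big(Y''1_{\cG_H}\big)\ge H/3.
\end{equation}

\subsection{Conclusion}
We now zoom in all the way, keeping the height fixed. To link consecutive blocks, we need to know that information essentially cannot increase.

By Lemma \ref{lem:two}, we may fix $\ell$ and $\eta_1$, uniformly on $\cG$, such that regular points with $e_{\xi,S,\ell}\le2\eta_1$ satisfy $D_{f,S}\le\eta_0$ for large $S$. For $\eta_2<\eta_1$ put
\[
\sJ_1(\cdot,S)=\sI[e_{\xi,S,\ell}/\eta_1],\qquad\sJ_2(\cdot,S)=\sI[e_{\xi,S,\ell+1}/\eta_2].
\]
By Proposition \ref{prop:cover} and \eqref{eq:star}, the differences $\sJ_1-\sI$ and $\sJ_2-\sI$ are tight on $\cG$. In every component, the growth bound gives $\sJ_2\le(b+1)\log S$ with probability tending to $1$.

For $2^n\le S$, the distance $e_{\xi,2^{-n}S,\ell}(\omega_n,\omega_n')$ is at most $O(\ell)$ times the maximal function, at $t_0$, of
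\[
t\mapsto1_{|t|\le\ell+1}\int_{|s|\le(\ell+1)S}|F_\xi(\omega)-F_\xi(\omega')|\,ds.
\]
Fix a small $\theta>0$. Apply the maximal inequality to each $\omega'$ in the ball defining $\sJ_2(\omega,S)$, and then Markov's inequality. If $\eta_2$ is small enough, then with probability at least $1-\theta$,
\begin{equation}\label{eq:mono}
\sJ_1(\omega_n,2^{-n}S)\le\sJ_2(\omega_0,S)+\log2\qquad\text{for all }0\le n\le\log_2S.
\end{equation}
Choose $C_*$, independently of $H$, such that on $\cG$ both $|\sJ_1-\sI|$ and $|\sJ_2-\sI|$ are at most $C_*$ outside an event of probability $\theta$, for large $S$.

Let $S=2^{qH}$ with $q\to\infty$, and write $\sI_i=\sI(\omega_{iH},2^{-iH}S)$. For $0\le i<q$, let $\mathcal A_i$ be the event that
\begin{itemize}
\item at the times $iH$ and $(i+1)H$ we are in $\cG$, and $\sJ_1,\sJ_2$ are within $C_*$ of $\sI$;
\item \eqref{eq:mono} holds starting from time $0$ and starting from time $(i+1)H$;
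\item $\sJ_2(\omega_0,S)\le(b+1)qH$, and the variables $Y',Y''$ of the $i$th block are at most $H/\theta$ in absolute value.
\end{itemize}
For all but boundedly many $i$, this event differs by probability $O(\theta)$ from the event that both times are in $\cG$.

If $\mathcal A_i$ and $\mathcal A_{i'}$ hold with $i<i'$, then $\sI_{i'}\le\sI_{i+1}+2C_*+1$ by \eqref{eq:mono}. Similarly $\sI_i\le\sJ_2(\omega_0,S)+C_*+1$. As $\sI\ge0$, we get
\[
\sum_{i<q}1_{\mathcal A_i}(\sI_i-\sI_{i+1})\le\min\big(\sJ_2(\omega_0,S),(b+1)qH\big)+(2C_*+1)q.
\]
Let $\mathsf M=\E\big(1_{\cG_H}\min(\sI_0,(b+1)qH)\big)$. Since $\cG_H$ has probability at least $1-2\delta$, the right-hand side has expectation at most
\[
\mathsf M+2\delta(b+1)qH+(2C_*+1)q+o(q).
\]

For the left-hand side we use stationarity and \eqref{eq:block}. By the Cauchy--Schwarz inequality, restricting to $\mathcal A_i$ costs $O(\sqrt\theta H)$ in each block. The terms $Y'$ occur at the scales $1,2^H,\ldots,2^{(q-1)H}$ and telescope to $\sI(\omega_0,S)-\sI(\omega_0,1)$. By Lemma \ref{lem:balls} they are bounded in $L^2$ on regular sets, so their truncated means add up to $\mathsf M+O(\sqrt\theta qH)+o(q)$. Together with \eqref{eq:gain}, this shows that the left-hand side has expectation at least
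\[
\mathsf M+\big(\tfrac13-O(\sqrt\theta)\big)qH-o(q).
\]
Dividing by $qH$ and letting $q\to\infty$, we arrive at
\[
\frac13\le\frac1{50}+O(\sqrt\theta)+\frac{2C_*+1}H.
\]
This is false if $\theta$ is small and then $H$ is large. The contradiction proves Theorem \ref{thm:process}. \qed

\end{document}
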